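# Lang's conjecture on homotheties holds up to index two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lang conjectured that the $\ell$-adic Galois image of an abelian variety over a number field contains all homotheties when $\ell$ is large. We prove that, for every abelian variety, it contains all squares of homotheties for all large $\ell$, and all homotheties for a set of primes of density one. We prove the full conjecture when the geometric endomorphism ring is $\mathbb Z$, and when every simple factor has odd dimension or dimension at most $7$. A version of the density one theorem holds for the cohomology of every smooth projective variety.

## 1. Introduction

Let $A$ be a nonzero abelian variety of dimension $g$ over a number field $K$. Put $\Gamma=\mathrm{Gal}(\overline K/K)$. Let $\rho_\ell$ be the representation of $\Gamma$ on the Tate module $T_\ell A$, and let $G_\ell\subset \mathrm{GL}(V_\ell A)$ be the Zariski closure of its image.

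Serre and Wintenberger [W] determined the non-solvable part of $\rho_\ell(\Gamma)$ for large $\ell$ in terms of $G_\ell$. Huryn [Hur] used this to prove finiteness of prime-order torsion over the maximal solvable extension of $K$, for $A$ without geometric CM factors. The remaining solvable part of the image is known in general only up to bounded index. The oldest question about it comes from Lang's 1965 paper on the Manin–Mumford problem [L].

**Conjecture (Lang).** For all large $\ell$, the group $\rho_\ell(\Gamma)$ contains the group $\mathbb Z_\ell^\times$ of homotheties.

The previously known results are surveyed in [GM].

* Bogomolov [B] proved that $\rho_\ell(\Gamma)$ contains an open subgroup of $\mathbb Z_\ell^\times$.
* Serre [S1, nos. 136 and 138] proved that it contains $(\mathbb Z_\ell^\times)^s$ for an integer $s\ge1$ independent of $\ell$.
* For large $\ell$ one can take $s=\mathrm{lcm}(1,\dots,2g)$. This is due to Galateau and Martínez [GM, §2], following [W].
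* Wintenberger [W] proved the conjecture when $g\le4$, and when $A$ satisfies the Mumford–Tate conjecture.

We prove the following.

**Theorem A.** *Let $A$ be any abelian variety over a number field.*

1. *For all large $\ell$, the group $\rho_\ell(\Gamma)$ contains $(\mathbb Z_\ell^\times)^2$.*
2. *For all $\ell$ in a set of natural density one, it contains $\mathbb Z_\ell^\times$.*

Combined with the independence theorem [S2], this gives an integer $M$ with the following property. If $P$ is a torsion point of order prime to $M$ and $d$ is prime to that order, then $d^2P$ is Galois conjugate to $P$.

**Theorem B.** *Lang's conjecture holds for $A$ in each of the following cases.*

1. $\mathrm{End}(A_{\overline K})=\mathbb Z$.
2. *Each simple factor of $A_{\overline K}$ has odd dimension, or has dimension $2$ or twice a prime, or satisfies the Mumford–Tate conjecture. This includes every $A$ whose simple factors have dimension at most $7$.*
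3. *The representations $\mathrm{Lie}\,G_\ell$ form a compatible system. That is, for almost all $v$, the characteristic polynomial of $\mathrm{Frob}_v$ on $\mathrm{Lie}\,G_\ell$ is rational and independent of $\ell$, for $v\nmid\ell$.*

**Theorem C.** *Let $Z$ be a smooth projective variety over a number field $K$, and let $i\ge1$. For all $\ell$ in a set of natural density one, and every $d\in\mathbb Z_\ell$ with $d^{\ell-1}=1$, some element of $\Gamma$ acts on $H^i(Z_{\overline K},\mathbb Q_\ell)$ as the scalar $d^i$.*

The exponent $i$ is optimal, as the $i$-th power of an elliptic curve shows. The statement with an unspecified exponent follows from Hui's work [H1, H2].

We do not prove Lang's conjecture in full. By Theorem A, a counterexample would have index exactly $2$ along an infinite set of primes of density zero. By Theorem B(3), its Lie algebras would not form a compatible system.

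**Method.** We never construct a $\mathbb Q$-form of the groups $G_\ell$. Instead we adjoin to $\mathbb Q$ the $n$-th roots of the Frobenius eigenvalues at one well-chosen prime $v$, and the $n$-th roots of a generator of $v$. The relation $\alpha\bar\alpha=p$ shows that a certain commutator with complex conjugation acts on these roots "as a homothety". We divide the Frobenius element of the given prime $\ell$ by this commutator, and realize the quotient as the Frobenius element of another prime $\ell'$. Artin reciprocity for $A[\ell']$ then produces a homothety on $A[\ell]$. The only loss comes from comparing the coroot lattices at $\ell$ and $\ell'$.

Comparing primes through Frobenius tori and their splitting fields is an idea of Serre and of Larsen and Pink [S1, LP1]. That weights determine short roots goes back to Larsen and Pink; see [P, §4].

## 2. Preliminaries

### 2.1. Setting

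In §§2–3 we work in the setting of Theorem C. Fix $K\subset\overline{\mathbb Q}\subset\mathbb C$. Put $\mathfrak G=\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$, and let $c\in\mathfrak G$ be complex conjugation.

Let $V_\ell$ be the semisimplified dual of $H^i(Z_{\overline K},\mathbb Q_\ell)$. We may assume that its dimension $N$ is positive. Let $G_\ell$ be the Zariski closure of the image of $\Gamma$. Let $\bar\rho_\ell$ be the semisimplified reduction of $V_\ell$, with image $\Gamma_\ell\subset \mathrm{GL}_N(\mathbb F_\ell)$. For $Z=A$ and $i=1$, Faltings' theorems show that $V_\ell=V_\ell A$, and that $\bar\rho_\ell$ is $A[\ell]$ for large $\ell$.

It suffices to prove the theorems after a finite extension of $K$. So we assume that $K$ is totally imaginary and Galois over $\mathbb Q$, and that the following known facts hold. The *formal character* of a reductive subgroup of $\mathrm{GL}_N$ means the character lattice of a maximal torus together with its multiset of $N$ weights.

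**(F1)** (Serre [S1, no. 133]; see [LP2, Theorem 1.2].) Every $G_\ell$ is connected, and its rank $r$ and formal character are independent of $\ell$. For $v$ in a set of density one, the eigenvalues of $\mathrm{Frob}_v$ generate a free abelian group of rank $r$.

**(F2)** (Serre [S2].) For some $C$, the map $\Gamma\to\prod_{\ell>C}\Gamma_\ell$ is surjective.

**(F3)** (Hui [H1, Theorem 2.0.5], [H2, Theorem 2.11].) For large $\ell$ there is a connected reductive group $H_\ell\subset \mathrm{GL}_{N,\mathbb F_\ell}$, with the same formal character as $G_\ell$, such that $\Gamma_\ell$ is a subgroup of $H_\ell(\mathbb F_\ell)$ of bounded index.

**(F4)** (Serre, Wintenberger [W]; see the main theorem of [Z].) For an abelian variety and large $\ell$, the closure $\mathcal G_\ell$ of $G_\ell$ in $\mathrm{GL}(T_\ell A)$ is a reductive group scheme, and its special fibre satisfies (F3). In this case we take $H_\ell$ to be that special fibre.

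Fix an even integer $n$ divisible by all the indices in (F3), and a generator $\zeta$ of $\mu_n$. A "large" prime is always prime to $n$, unramified in $K$, and of good reduction. Its lower bound does not depend on the primes $v$ chosen below unless we say so.

It is enough to find scalars in $\Gamma_\ell$. Indeed, suppose $\bar\rho_\ell(\gamma)$ is a scalar $d$. The prime-to-$\ell$ part of the $\ell$-adic image of $\gamma$ has finite order, and all its eigenvalues reduce to $d$. So it is the Teichmüller lift of $d$, even before semisimplification. For abelian varieties, Serre's theorem on $s$-th powers supplies $1+\ell\mathbb Z_\ell$ for large $\ell$. In particular, Theorem C implies Theorem A(2).

### 2.2. Choosing Frobenius elements

Maximal tori of $H_\ell$ are always taken over $\mathbb F_\ell$. Call an element of a maximal torus $S$ *regular* if the distinct weights of $S$ in $\overline{\mathbb F}_\ell^N$ take distinct values on it. Let $H_\ell^{sc}$ be the simply connected cover of the derived group, $S^{sc}\subset H_\ell^{sc}$ the preimage of $S$, and $H_\ell^+$ the image of $H_\ell^{sc}(\mathbb F_\ell)$ in $H_\ell(\mathbb F_\ell)$.

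**Lemma 2.1.** *Let $S$ be a maximal torus of $H_\ell$.*

(a) *The map $S(\mathbb F_\ell)/\mathrm{im}\,S^{sc}(\mathbb F_\ell)\to H_\ell(\mathbb F_\ell)/H_\ell^+$ is an isomorphism.*

(b) *Let $\ell$ be large in terms of $B$. Every subgroup of $H_\ell(\mathbb F_\ell)$ of index at most $B$ contains $H_\ell^+$, and each of its cosets contains a regular element of $S(\mathbb F_\ell)$.*

*Proof.* (a) Injectivity is clear. The map $H_\ell^{sc}\times S\to H_\ell$ is a torsor under the torus $S^{sc}$, so it is onto on $\mathbb F_\ell$-points by Lang's theorem.

(b) By Steinberg's theorem, $H_\ell^+$ is generated by elements of $\ell$-power order. These act trivially on any set with fewer than $\ell$ elements, which proves the first claim. By (a), each coset then contains at least $(\ell-1)^r/B$ points of $S(\mathbb F_\ell)$.

A non-regular point is killed by a nonzero difference of two weights, and by all Galois conjugates of that difference. The common kernel of these characters is of multiplicative type and has dimension less than $r$. Its number of components is bounded in terms of the formal character. So there are only $O(\ell^{r-1})$ non-regular points. ∎

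In particular, for large $\ell$,
$$\Gamma_\ell\ \text{ contains } H_\ell^+ \text{ and all $n$-th powers in } H_\ell(\mathbb F_\ell).\tag{1}$$

Call a prime $v$ of $K$ *generic* if it has degree one over an odd prime $p$, is of good reduction, and satisfies the last condition of (F1). Generic primes have density one, and we may discard finitely many of them.

**Lemma 2.2.** *Let $\Delta\subset\Gamma$ be an open normal subgroup of index at most $B$, and let $\gamma\in\Gamma$. Let $\Sigma$ be a finite set of primes, all large in terms of $B$. Choose a maximal torus $S_\ell\subset H_\ell$ for each $\ell\in\Sigma$. Then there is a generic $v$, not above $\Sigma$, with a Frobenius element $\mathrm{Frob}_v\in\gamma\Delta$ such that $\bar\rho_\ell(\mathrm{Frob}_v)$ is a regular element of $S_\ell$ for every $\ell\in\Sigma$.*

*Proof.* By (F2), the image of $\Delta$ in $\prod_{\ell\in\Sigma}\Gamma_\ell$ has index at most $B$. It contains the product of its intersections with the factors, and each of these has index at most $B$. Apply Lemma 2.1(b) in each factor, and then Chebotarev's theorem. ∎

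### 2.3. Frobenius tori

Let $v$ be generic. Let $X_v\subset\overline{\mathbb Q}^\times$ be the group generated by the Frobenius eigenvalues, and let $Y_v$ be its dual lattice. Let $T_v$ be the $\mathbb Q$-torus with character group $X_v$. The inclusion $X_v\subset\overline{\mathbb Q}^\times$ is a point $\pi=\pi_v\in T_v(\mathbb Q)$.

The letter $\lambda$ denotes a place of $\overline{\mathbb Q}$ above a prime $\ell\ne p$. We write $\sigma_\lambda\in\mathfrak G$ for an arithmetic Frobenius element at $\lambda$.

The element $\mathrm{Frob}_v$ generates a Zariski dense subgroup of a maximal torus of $G_\ell$, and $\lambda$ identifies the character group of this torus with $X_v$. So the roots and the coroot lattice of $G_\ell$ become
$$\Phi_{v,\lambda}\subset X_v,\qquad Q_{v,\lambda}\subset Y_v .$$
The roots are the eigenvalues other than $1$ of $\mathrm{Frob}_v$ on $\mathrm{Lie}\,G_\ell$.

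Let $\ell$ be large, and let $t\in\Gamma_\ell$ be the semisimple part of $\bar\rho_\ell(\mathrm{Frob}_v)$. Call $\lambda$ *good for $v$* if both of the following hold:

* distinct Frobenius eigenvalues remain distinct modulo $\lambda$;
* $t$ lies in a maximal torus $S\subset H_\ell$ for which there is an isomorphism $X_v\cong X^*(S)$ that takes eigenvalues to weights, and takes each $x$ to a character with value $x\bmod\lambda$ at $t$.

Such an isomorphism matches $\sigma_\lambda$ with Frobenius, because the weights are distinguished by their values at $t$.

**Lemma 2.3.** (a) *For fixed generic $v$, all places above all but finitely many $\ell$ are good for $v$.*

(b) *In the case of an abelian variety, let $\ell$ be large. If distinct eigenvalues remain distinct modulo $\lambda$, then $\lambda$ is good for $v$, and $(H_\ell,S)$ has roots $\Phi_{v,\lambda}$ and coroot lattice $Q_{v,\lambda}$. This applies whenever $\bar\rho_\ell(\mathrm{Frob}_v)$ is a regular element of a maximal torus.*

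*Proof.* (a) Choose a maximal torus $S\ni t$, with weights $\chi_1,\dots,\chi_N$. Order the eigenvalues so that $\alpha_j\equiv\chi_j(t)$. The lattices of relations in $\mathbb Z^N$ among the $\chi_j$ and among the $\alpha_j$ differ by a permutation of coordinates, by (F3).

If these lattices are unequal, the first is not contained in the second. Then $\lambda$ divides a nonzero number $\prod\alpha_j^{m_j}-1$, which can be taken from a finite list depending only on $v$. So the lattices are equal for all but finitely many $\ell$. The first condition of goodness also excludes only finitely many $\ell$.

(b) Over an unramified extension of $\mathbb Z_\ell$, the Tate module is the direct sum of the Frobenius eigenspaces. So the closure of the Frobenius torus in $\mathcal G_\ell$ is a maximal torus over $\mathbb Z_\ell$. Take $S$ to be its special fibre. The two fibres of a reductive group scheme have the same root datum.

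For the last sentence, a regular element has as many distinct eigenvalues as there are distinct weights. ∎

Call a large prime $\ell$ *split* if it splits completely in $K(\mu_n)$ and $H_\ell$ has a split maximal torus. Apply Lemma 2.3(a) to one generic prime $v_0$, and take $\ell$ split in $\mathbb Q(X_{v_0})$. This shows that infinitely many split primes split completely in any given number field.

If $\bar\rho_\ell(\mathrm{Frob}_v)$ is a regular element of a split torus, then $\sigma_\lambda$ fixes $X_v$ pointwise. Indeed, the reductions of the distinct eigenvalues are distinct and lie in $\mathbb F_\ell$.

### 2.4. Kummer cocycles

Let $T$ be a $\mathbb Q$-torus with cocharacter lattice $Y$. We write $T[n]=Y\otimes\mu_n$ additively. For $a\in T(\mathbb Q)$, choose an $n$-th root and put
$$\kappa_a(\sigma)=\sigma(a^{1/n})/a^{1/n}\in T[n]\qquad(\sigma\in\mathfrak G).$$
Its class modulo $(\sigma-1)T[n]$ does not depend on the root. If $h\in\mathfrak G$ acts trivially on $T[n]$, then
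$$\kappa_a(h\sigma)=\kappa_a(h)+\kappa_a(\sigma),\qquad \kappa_a(\sigma h\sigma^{-1})=\sigma\kappa_a(h).\tag{2}$$

For a torus $S$ over $\mathbb F_\ell$, the same formula and Lang's theorem give a functorial isomorphism
$$S(\mathbb F_\ell)/S(\mathbb F_\ell)^n\cong S[n]/(\mathrm{Fr}-1)S[n].$$
We call the image of a point its *Kummer class*. If $\lambda$ is good for $v$, the Kummer class of $t$ is represented by $\kappa_\pi(\sigma_\lambda)$.

## 3. Complex conjugation and the proof of Theorem C

Let $v$ be generic and put $q=p^i$. By the theorems of Weil and Deligne, each eigenvalue satisfies $\alpha\,c(\alpha)=q$. So $q\in X_v$, and the formula $|x|^2=q^{\langle x,w\rangle}$ defines an element $w\in Y_v$. It takes the value $1$ on every eigenvalue, so it is the cocharacter of homotheties. Dualizing $x\,c(x)=q^{\langle x,w\rangle}$ gives
$$y+cy=\langle q,y\rangle\,w\qquad(y\in Y_v).\tag{3}$$

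For $h\in\mathfrak G$ put $h^*=h\,c\,h^{-1}c$. If $h$ fixes a Galois number field pointwise, so does $h^*$.

**Lemma 3.1.** *Suppose $h$ fixes $\mu_n$ and the splitting field of $T$. If $\kappa_a(h)=y\otimes\zeta$, then $\kappa_a(h^*)=(y+cy)\otimes\zeta$. In particular, if $h$ fixes $\mu_n$ and $X_v$, then*
$$\kappa_\pi(h^*)=w\otimes\kappa_q(h).$$

*Proof.* By (2), $\kappa_a(h^*)=(1-c)\kappa_a(h)$, and $c$ inverts $\zeta$. The second formula follows from (3), since the character $q$ takes the value $q$ at $\pi$. ∎

*Proof of Theorem C.* For generic $v$, let $\mathcal U_v$ be the set of $\sigma\in\mathfrak G$ such that
$$\kappa_\pi(\sigma)\in w\otimes\xi^i+(\sigma-1)T_v[n]\quad\text{for some generator }\xi\text{ of }\mu_n .$$
Membership depends only on the restriction of $\sigma$ to $\mathbb Q(\mu_n,X_v^{1/n})$. This Galois field has degree at most $1/\delta$, where $\delta=(N!\,n^{r+1})^{-1}$.

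Suppose that $\lambda$ is good for $v$ and $\sigma_\lambda\in\mathcal U_v$. Let $d\in\mathbb F_\ell^\times$ have Kummer class $\xi$. Then $t\,d^{-i}$ is an $n$-th power in $S(\mathbb F_\ell)$, so $d^i\in\Gamma_\ell$ by (1). Since $d$ generates $\mathbb F_\ell^\times$ modulo $n$-th powers, $\Gamma_\ell$ contains all $i$-th powers of scalars.

It now suffices to show that $\mathcal U=\bigcup_v\mathcal U_v$ has Haar measure $1$. For then finite subunions have measure arbitrarily close to $1$, and we can apply Chebotarev's theorem and Lemma 2.3(a) to them.

*Claim: $\mathcal U$ is dense.* Let $F$ be a Galois number field, and let $\mathcal C$ be a coset of $\mathrm{Gal}(\overline{\mathbb Q}/F)$. Choose a place $\lambda_1$ above a large prime $\ell_1$ with $\sigma_1=\sigma_{\lambda_1}\in\mathcal C$. Then choose a much larger split prime $\ell_0$ that splits completely in $F$, and a place $\lambda_0$ above it.

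The field cut out by $\bar\rho_{\ell_1}$ is unramified at $\ell_0$. So it is linearly disjoint from the degree $n$ subfield of $\mathbb Q(\mu_{\ell_0})$. Lemma 2.2, with $B=n|\Gamma_{\ell_1}|$, gives a generic $v$ with $p\neq\ell_0,\ell_1$ such that:

* $\bar\rho_{\ell_1}(\mathrm{Frob}_v)=1$;
* $p$ generates $\mathbb F_{\ell_0}^\times$ modulo $n$-th powers;
* $\bar\rho_{\ell_0}(\mathrm{Frob}_v)$ is a regular element of a split torus.

Every $x\in X_v$ is congruent to $1$ modulo $\lambda_1$, so it has a unique $n$-th root congruent to $1$. These roots define an $n$-th root of $\pi$ fixed by $\sigma_1$. Hence $\kappa_\pi(\sigma_1)\in(\sigma_1-1)T_v[n]$.

The element $h=\sigma_{\lambda_0}$ fixes $F$, $\mu_n$ and $X_v$, and $\xi=\kappa_p(h)$ generates $\mu_n$. Lemma 3.1 gives $\kappa_\pi(h^*)=w\otimes\xi^i$. By (2), $h^*\sigma_1\in\mathcal C\cap\mathcal U_v$. This proves the claim.

Because of the degree bound, a set $\mathcal U_v$ that meets $\mathcal C$ fills a proportion at least $\delta$ of $\mathcal C$. So the closed set $\mathcal Z=\mathfrak G\setminus\mathcal U$ satisfies
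$$\mathrm{vol}(\mathcal Z)\le(1-\delta)\,\mathrm{vol}\bigl(\mathcal Z\cdot \mathrm{Gal}(\overline{\mathbb Q}/F)\bigr)$$
for every $F$. As $F$ grows, the right side tends to $(1-\delta)\,\mathrm{vol}(\mathcal Z)$. Hence $\mathrm{vol}(\mathcal Z)=0$. ∎

## 4. Reaching every large prime

From now on $Z=A$ and $i=1$, so $q=p$.

Let $R=\mathrm{Res}_{K/\mathbb Q}\mathbb G_m$. Its cocharacter lattice is the permutation module $\mathbb Z^I$ on $I=\mathrm{Hom}(K,\overline{\mathbb Q})$, with basis $[\tau]$. For large $\ell$ we have $R(\mathbb F_\ell)=(\mathcal O_K/\ell)^\times$. Kummer classes identify this group modulo $n$-th powers with $R[n]/(\sigma_\lambda-1)R[n]$.

A *primary generator* of a generic prime $v$ is a generator $\varpi\in K^\times=R(\mathbb Q)$ of the ideal $v$ that is an $n$-th power in the completion at every place of bad reduction. Its norm is $p$, since $K$ is totally imaginary.

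**Lemma 4.1.** *Let $\ell$ be large, and let $\theta$ be a homomorphism from $\Gamma_\ell$ to an abelian group $M$ killed by $n$. There is a homomorphism $f:(\mathcal O_K/\ell)^\times\to M$ with*
$$\theta(\bar\rho_\ell(\mathrm{Frob}_v))=f(\varpi)$$
*for every generic $v\nmid\ell$ with a primary generator $\varpi$. The image of $f$ is generated by the images of the inertia groups above $\ell$.*

*Proof.* By Artin reciprocity, the product of the local symbols of $\varpi$ for $\theta\circ\bar\rho_\ell$ is trivial. Only $v$ and the places above $\ell$ contribute. Let $f$ be the inverse of the product of the local symbols on units above $\ell$. It factors through the residue fields because $\ell\nmid n$. ∎

**Lemma 4.2.** *Let $\Sigma$ be a set of at most $s$ primes, all large in terms of $s$. For each $\ell\in\Sigma$, choose $a_\ell\in(\mathcal O_K/\ell)^\times$ and a maximal torus $S_\ell\subset H_\ell$. Then there is a generic $v$, not above $\Sigma$, with a primary generator $\varpi$ such that for every $\ell\in\Sigma$:*

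* *$\varpi\equiv a_\ell$ up to $n$-th powers;*
* *$\bar\rho_\ell(\mathrm{Frob}_v)$ is a regular element of $S_\ell$.*

*Proof.* Let $U$ be the group of idèles that are units at all finite places and are $n$-th powers at the bad places and above $\Sigma$. The class field of $K^\times U$ has degree bounded in terms of $A$, $K$, $n$ and $s$.

Let $a$ be an idèle lifting the $a_\ell$ above $\Sigma$ and equal to $1$ elsewhere. Let $z_v$ be a uniformizer at $v$, viewed as an idèle. The condition $z_va\in K^\times U$ prescribes the Frobenius of $v$ in this class field, and it provides the required $\varpi$. Now apply Lemma 2.2. ∎

Let $\mathfrak G_v\subset\mathfrak G$ be the subgroup fixing $K$, $\mu_n$ and $X_v$ pointwise. We write $Q_{v,\lambda}\otimes\mu_n$ also for its image in $T_v[n]$. For $\lambda$ good for $v$ and $b\mid n$, Lemmas 2.1(a) and 2.3(b) give
$$\bigl(H_\ell(\mathbb F_\ell)/H_\ell^+\bigr)\otimes\mathbb Z/b\ \cong\ T_v[n]\big/\bigl(Q_{v,\lambda}\otimes\mu_n+(\sigma_\lambda-1)T_v[n]+bT_v[n]\bigr).\tag{4}$$
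Under this isomorphism $t=\bar\rho_\ell(\mathrm{Frob}_v)$ corresponds to $\kappa_\pi(\sigma_\lambda)$.

**Proposition 4.3.** *Let $v$ be generic with primary generator $\varpi$. Let $b\mid n$, and let $\mathcal L$ be a set of primes of Dirichlet density one. Suppose $\sigma\in\mathfrak G$ and $h\in\mathfrak G_v$ satisfy*
$$\kappa_\varpi(\sigma)-\kappa_\varpi(h)\in(\sigma-1)R[n]+bR[n].$$
*Then there is a place $\lambda'\nmid p$ above a prime of $\mathcal L$ such that*
$$\kappa_\pi(\sigma)-\kappa_\pi(h)\in Q_{v,\lambda'}\otimes\mu_n+(\sigma-1)T_v[n]+bT_v[n].$$

*Proof.* Put $\sigma'=h^{-1}\sigma$. It acts on $R[n]$ and on $T_v[n]$ as $\sigma$ does. By (2), $\kappa(\sigma')=\kappa(\sigma)-\kappa(h)$ for both cocycles.

Consider the Galois number field generated by $K$, $\mu_n$, and the $n$-th roots of the elements of $X_v$ and of the conjugates of $\varpi$. By Chebotarev's theorem and Lemma 2.3(a), there is a place $\lambda'$ above a large prime $\ell'\in\mathcal L$, good for $v$, whose Frobenius agrees with $\sigma'$ on this field.

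The hypothesis says that $\varpi$ is a $b$-th power modulo $\ell'$. Apply Lemma 4.1 to the map from $\Gamma_{\ell'}$ to the left side of (4) at $\ell'$. It shows that $\bar\rho_{\ell'}(\mathrm{Frob}_v)$ has trivial image there. By (4), this is the conclusion. ∎

**Proposition 4.4.** *Let $k\ge1$, and let $\mathcal L$ be a set of primes of Dirichlet density one. Suppose that*
$$k\,Q_{v,\lambda'}\subset Q_{v,\lambda}$$
*for all generic $v$ and all $\lambda,\lambda'\nmid p$ with $\lambda'$ above $\mathcal L$. Then $\Gamma_\ell$ contains the $k$-th powers of all scalars, for every large $\ell$.*

*Proof.* Fix $\tau\in I$, a split prime $\ell_0$ large enough for Lemma 4.2 with $s=2$, and a place $\lambda_0$ above it. Let $\ell\ne\ell_0$ be any large prime. Choose $\lambda$ above $\ell$ and put $\sigma=\sigma_\lambda$.

By Lemma 4.2 we can choose $(v,\varpi)$ such that:

* at $\lambda_0$, the Kummer class of $\varpi$ is $[\tau]\otimes\zeta$, and $\bar\rho_{\ell_0}(\mathrm{Frob}_v)$ is a regular element of a split torus;
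* at $\lambda$, the Kummer class of $\varpi$ is that of $([\tau]+[c\tau])\otimes\zeta$, and $t=\bar\rho_\ell(\mathrm{Frob}_v)$ is a regular element of a maximal torus.

Then $\sigma_{\lambda_0}\in\mathfrak G_v$. Since $\varpi$ has norm $p$, we have $\kappa_p(\sigma_{\lambda_0})=\zeta$. Put $h=\sigma_{\lambda_0}^*\in\mathfrak G_v$. Lemma 3.1 gives
$$\kappa_\varpi(h)=([\tau]+[c\tau])\otimes\zeta,\qquad \kappa_\pi(h)=w\otimes\zeta .$$

So Proposition 4.3 applies to $\sigma$ and $h$, with $b=n$. Multiplying its conclusion by $k$ gives
$$k\bigl(\kappa_\pi(\sigma)-w\otimes\zeta\bigr)\in Q_{v,\lambda}\otimes\mu_n+(\sigma-1)T_v[n].$$
Let $d\in\mathbb F_\ell^\times$ have Kummer class $\zeta$. By (4) and (1), $(t/d)^k\in\Gamma_\ell$. Hence $d^k\in\Gamma_\ell$. Finally, $d$ generates $\mathbb F_\ell^\times$ modulo $n$-th powers, and those lie in $\Gamma_\ell$ by (1). ∎

## 5. Comparing root systems

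Fix a generic $v$, and write $X_v$ additively. Since the $G_\ell$ are connected, all endomorphisms of $A$ are defined over $K$. Let $E$ be the centre of $\mathrm{End}(A)\otimes\mathbb Q$.

Let $\varphi:E\to\overline{\mathbb Q}$ be an algebra homomorphism, and extend the scalars of $V_\ell$ to $\overline{\mathbb Q}_\ell$ using $\lambda$. By Faltings' theorem, the $\varphi$-eigenspace is a multiple of an irreducible representation $U_{\lambda,\varphi}$.

The set $\Omega_\varphi\subset X_v$ of weights of $U_{\lambda,\varphi}$ does not depend on $\lambda$. To see this, consider the commutative subalgebra of $\mathrm{End}(A_v)\otimes\mathbb Q$ generated by $E$ and Frobenius. After tensoring with $\mathbb Q_\ell$ it acts faithfully on $V_\ell$. So the pairs $(\varphi,\alpha)$ that occur are exactly its homomorphisms to $\overline{\mathbb Q}$.

By Pink [P, Corollary 5.11], the simple factors of $G_\ell$ are of classical type, and $U_{\lambda,\varphi}$ is a tensor product of minuscule representations of those factors that act on it nontrivially. Let $\Phi_{\lambda,\varphi}$ be the set of roots of these factors, so that $\Phi_{v,\lambda}=\bigcup_\varphi\Phi_{\lambda,\varphi}$. We count all roots of a simply laced factor as short.

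**Lemma 5.1.** *The short roots of $\Phi_{\lambda,\varphi}$ are the edge vectors of the convex hull of $\Omega_\varphi$. In particular, they do not depend on $\lambda$.*

*Proof.* The polytope is a product over the simple factors, so we may assume there is one factor. The vertices of a face form an orbit of a parabolic subgroup of the Weyl group. So the ends of an edge are exchanged by a reflection. As the weights are minuscule, they differ by a root.

In the simply laced case the Weyl group is transitive on roots, and we are done. Otherwise we have the spin representation of $B_m$ or the standard representation of $C_m$. The polytope is then a cube or a cross-polytope, and its edge vectors are the short roots. ∎

The form $\sum_\alpha\langle\alpha,y\rangle\langle\alpha,y'\rangle$ on $Y_v$, summed over the eigenvalues, is positive definite. It is invariant under the Weyl group for every $\lambda$. Hence a root determines its coroot, independently of $\lambda$.

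*Proof of Theorem A(1).* In types $B$ and $C$, each long root $\beta$ is a sum of two orthogonal short roots $\alpha_1,\alpha_2$, and $2\beta^\vee=\alpha_1^\vee+\alpha_2^\vee$. By Lemma 5.1, $2Q_{v,\lambda'}\subset Q_{v,\lambda}$ for all $\lambda,\lambda'$. Apply Proposition 4.4 with $k=2$. ∎

*Proof of Theorem B(3).* The hypothesis is preserved by finite extension of $K$. It says that $\Phi_{v,\lambda}$, and hence $Q_{v,\lambda}$, is independent of $\lambda$. Apply Proposition 4.4 with $k=1$. ∎

*Proof of Theorem B(2).* Again it suffices to show that $\Phi_{v,\lambda}$ is independent of $\lambda$. We treat the roots coming from each simple factor $A'$ of $A$ separately.

Suppose $A'$ satisfies the Mumford–Tate conjecture. Kisin and Zhou [KZ] proved that, for $p>2$ and good reduction, the semisimple conjugacy class of $\mathrm{Frob}_v$ in the Mumford–Tate group is rational and independent of $\ell$. So its eigenvalues on the Lie algebra are independent of $\lambda$, as required.

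Now let $g'=\dim A'$ be odd, $2$, or twice a prime. Let $\varphi$ belong to $A'$. Put $U=U_{\lambda,\varphi}$ and $D=\dim U=|\Omega_\varphi|$.

The irreducible components of the short root system give a product decomposition of $\Omega_\varphi$, which is independent of $\lambda$. A factor $B_m$ contributes $m$ components of type $A_1$. A factor $C_m$ with $m\ge3$ contributes one component of type $D_m$, whose weights form a cross-polytope. So $\Phi_{\lambda,\varphi}$ is determined by two kinds of choices:

* a partition of the $A_1$-components into blocks, where a block of size $m$ gives $B_m$;
* for each cross-polytope component with $m\ge3$, a choice between $C_m$ and $D_m$.

Call each such cross-polytope a *site*. Call the set of all $A_1$-components a site if it has at least two members. Each site contributes an even factor, at least $4$, to $D$. Since $D\mid 2g'$, the hypothesis on $g'$ leaves room for at most one site. If there is none, we are done.

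*Albert types I, II and III.* The polarization gives $U$ a nondegenerate form invariant under the derived group. It is alternating in types I and II and symmetric in type III. Its sign is the product of the signs of the tensor factors.

If the site is a cross-polytope or a pair of $A_1$-components, there are two choices and they have opposite signs. So the choice is determined. Otherwise $8\mid D$. Then $g'=4$, $D=8$, and $A'$ has type I. Among $A_1^3$, $B_2\times A_1$ and $B_3$, only the first is symplectic.

*Albert type IV.* Here $D\mid g'$. A site can exist only if $D=g'$, the endomorphism algebra of $A'$ is imaginary quadratic, and the site accounts for all of $U$. There are then two choices. In one of them the derived group acts as $\mathrm{Sp}(U)$, and we exclude that choice.

In that case $U\cong U^\vee\otimes\theta$ for an algebraic character $\theta$ of $G_\ell$. As $A'$ is simple of dimension greater than $1$, both embeddings of the quadratic field occur in $\mathrm{Lie}\,A'$ [Sh, Proposition 14]. So both Hodge–Tate weights $0$ and $1$ occur in $U$, for every embedding of $K$ in $\overline{\mathbb Q}_\ell$. Therefore all Hodge–Tate weights of $\theta$ equal $1$, and $\theta$ is the cyclotomic character times a character of finite order. The latter is trivial because $G_\ell$ is connected.

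The Weil pairing now gives $U_{\lambda,\varphi}\cong U^\vee(1)\cong U_{\lambda,\bar\varphi}$. This contradicts Faltings' theorem. ∎

## 6. Trivial endomorphism ring

We prove Theorem B(1). Assume $\mathrm{End}(A_{\overline K})=\mathbb Z$. Then $V_\ell$ is absolutely irreducible. So the coroots span the kernel of $\langle p,\cdot\rangle$ in $Y_v\otimes\mathbb Q$, and $\langle p,w\rangle=2$.

We use Pink's theorem [P, Theorem 5.13]. It gives a reductive group $G$ over $\mathbb Q$, with $\mathbb Q$-simple derived group, such that $G_\ell\cong G_{\mathbb Q_\ell}$ for all $\ell$ in a set $\mathcal L$ of Dirichlet density one. All geometric simple factors of $G$ therefore have the same type.

If this type is simply laced, Lemma 5.1 shows that Proposition 4.4 applies with $k=1$. For types $B$ and $C$ we use the following criterion.

**Lemma 6.1.** *Let $\ell$ be large and let $\lambda$ be good for $v$. Suppose that the Kummer class of $t$ is represented by $y\otimes\zeta$, where $\langle p,y\rangle$ is odd and $2y-\langle p,y\rangle w\in Q_{v,\lambda}$. Then $\Gamma_\ell$ contains all scalars.*

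*Proof.* Let $d\in\mathbb F_\ell^\times$ have Kummer class $\zeta$. It is a non-square. By (4) and (1), $t^2d^{-\langle p,y\rangle}\in\Gamma_\ell$. So $\Gamma_\ell$ contains a non-square scalar. It contains the squares by Theorem A(1). ∎

### 6.1. Type $B_m$ with $m\ge2$

By Lemma 5.1, every simple factor of every $G_\ell$ has type $A_1$ or $B$. So the Weyl group contains an element $w_0$ that acts as $-1$ on the coroots. For every $y\in Y_v$,
$$2y-\langle p,y\rangle w=y-w_0y\in Q_{v,\lambda}.$$
By Lemma 2.2, choose $v$ with $t$ regular and with $p$ a non-square modulo $\ell$. Then $\langle p,y\rangle$ is odd for any $y\otimes\zeta$ representing the class of $t$. Lemma 6.1 applies.

### 6.2. Type $C_m$ with $m\ge3$

By Lemma 5.1, every $V_\ell$ is geometrically a tensor product of standard representations of groups $\mathrm{Sp}_{2m}$ or $\mathrm{SO}_{2m}$. At least one factor is symplectic, because $V_\ell$ is.

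Let $J_v$ be the $\mathfrak G$-set of components of the short root system in $X_v$. For $j\in J_v$, let $\pm x_{j,1},\dots,\pm x_{j,m}\in X_v\otimes\mathbb Q$ be the weights of the $j$-th factor. The weights of $V_\ell$ are the elements $\frac12p+\sum_j\pm x_{j,a_j}$.

For $y\in Y_v$, the number $\langle 2x_{j,a},y\rangle$ is an integer whose parity $\epsilon_j(y)$ does not depend on $a$. This defines a $\mathfrak G$-equivariant map
$$\epsilon:Y_v\to\mathbb F_2^{J_v},\qquad \sum_j\epsilon_j(y)\equiv\langle p,y\rangle\pmod 2.\tag{5}$$
It kills every $Q_{v,\lambda}$. It is onto: the basis vector $[j]$ is the image of the cocharacter with value $1$ on $p$, value $\frac12$ on each $x_{j,a}$, and value $0$ on the other factors. We also write $\epsilon$ for the induced map on $T_v[n]$.

Suppose $\epsilon(y)=[j]$, where the factor $j$ is symplectic at $\lambda$. Then $\langle p,y\rangle$ is odd. The element $2y-\langle p,y\rangle w$ has integer coordinates in factor $j$ and even coordinates in the others, so it lies in $Q_{v,\lambda}$. Since $\epsilon$ is onto, Lemma 6.1 reduces us to finding $v$, with $\lambda$ good for $v$, such that
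$$\epsilon\kappa_\pi(\sigma_\lambda)\equiv[j]\pmod{(\sigma_\lambda-1)\mathbb F_2^{J_v}}\quad\text{for some symplectic factor }j.\tag{6}$$

Let $J_\ell$ be the set of geometric simple factors of $H_\ell$. The adjoint group of $H_\ell$ has a cover over $\mathbb F_\ell$ which is geometrically the product of the groups $\mathrm{Sp}_{2m}$ and $\mathrm{SO}_{2m}$ above. Its kernel is $\mu_2^{J_\ell}$. The connecting map is a homomorphism
$$\epsilon_\ell:H_\ell(\mathbb F_\ell)\to H^1(\mathbb F_\ell,\mu_2^{J_\ell})=\mathbb F_2^{J_\ell}/(\mathrm{Fr}-1).$$
On a maximal torus it is $\epsilon$ applied to the Kummer class. In particular, for $\lambda$ good for $v$ we have $J_v\cong J_\ell$, and $\epsilon_\ell(t)$ is the class of $\epsilon\kappa_\pi(\sigma_\lambda)$.

Lemma 4.1 attaches to $\epsilon_\ell$ a homomorphism
$$f_\ell:\ (\mathcal O_K/\ell)^\times\otimes\mathbb Z/2=\mathbb F_2^I/(\sigma_\lambda-1)\longrightarrow \mathbb F_2^{J_\ell}/(\mathrm{Fr}-1).$$
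We will show that $f_\ell$ is onto for every large $\ell$. Then $\epsilon_\ell$ is onto on $\Gamma_\ell$, and Lemma 2.2 with $\Delta=\ker(\epsilon_\ell\circ\bar\rho_\ell)$ gives (6).

**Step 1: $\mathfrak G$ is transitive on $J_v$.** For $\lambda$ above $\mathcal L$, the element $\sigma_\lambda$ has as many fixed points on $J_v$ as on the set of geometric simple factors of $G$. By Chebotarev's theorem, the two permutation characters are equal. The second action is transitive, so the first is too.

**Step 2: for a split prime $\ell$, the image of $f_\ell$ contains a basis vector.** The group $\mathcal G_\ell$ is split, since its special fibre is. Fix a place of $K$ above $\ell$. Its Hodge–Tate cocharacter has only two weights on the tensor product $V_\ell$. So it is nontrivial in at most one simple factor of the adjoint group.

The Lie algebra of any other factor is a crystalline representation with all Hodge–Tate weights zero, and is therefore unramified. So all coordinates of $\epsilon_\ell$ but one vanish on the inertia group.

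By (5) and Lemma 2.1(a), the sum of the coordinates of $\epsilon_\ell$ is the class of the symplectic multiplier modulo squares. The multiplier is the cyclotomic character, so this sum is nontrivial on inertia. The last sentence of Lemma 4.1 gives the claim.

**Step 3: auxiliary primes.** We choose distinct split primes, all large enough for Lemma 4.2 with $s=2^{|I|}+2$, and a place above each. Take one prime $\ell_a$ for each $a\in\mathbb F_2^I$, and one further prime $\ell_\bullet$. By Step 2, choose $a_\bullet$ such that $f_{\ell_\bullet}(a_\bullet)$ is a basis vector. Put
$$\mathcal N=\{a\in\mathbb F_2^I: f_{\ell_a}(a)=0\}.$$

Call $(v,\varpi)$ *adapted* if both of the following hold:

* at each auxiliary prime, $\mathrm{Frob}_v$ maps to a regular element of a split torus;
* modulo squares, $\varpi$ has class $a$ at each $\ell_a$ and class $a_\bullet$ at $\ell_\bullet$.

Let $(v,\varpi)$ be adapted. The Frobenius elements at the auxiliary places lie in $\mathfrak G_v$. So the homomorphism $\kappa_\varpi\bmod 2:\mathfrak G_v\to\mathbb F_2^I$ is onto. By Proposition 4.3 with $\sigma=1$ and $b=2$, its kernel is killed by $\epsilon\kappa_\pi$. Hence there is a linear map
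$$F_v:\mathbb F_2^I\to\mathbb F_2^{J_v}\quad\text{with}\quad \epsilon\kappa_\pi(h)=F_v(\kappa_\varpi(h))\ \text{ for } h\in\mathfrak G_v .$$
By (2), $F_v$ is $\mathfrak G$-equivariant.

Evaluating at the Frobenius element of $\ell_a$ shows that $F_v(a)=0$ if and only if $a\in\mathcal N$. Evaluating at that of $\ell_\bullet$ shows that the image contains a basis vector, so $F_v$ is onto by Step 1. Thus $F_v$ induces an isomorphism of $\mathfrak G$-modules
$$\mathbb F_2^I/\mathcal N\cong\mathbb F_2^{J_v},\tag{7}$$
and $\mathcal N$ does not depend on the adapted pair.

**Step 4: $f_\ell$ is onto.** Let $\ell$ be large and distinct from the auxiliary primes, and put $\sigma=\sigma_\lambda$. Given $a\in\mathbb F_2^I$, Lemma 4.2 provides an adapted pair $(v,\varpi)$ such that $\lambda$ is good for $v$ and $\varpi$ has the class of $a$ at $\lambda$, modulo squares.

Choose $h\in\mathfrak G_v$ with $\kappa_\varpi(h)\equiv a\pmod 2$. Proposition 4.3 with $b=2$ gives
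$$f_\ell(a)=\epsilon\kappa_\pi(\sigma)=F_v(a)\quad\text{in }\ \mathbb F_2^{J_v}/(\sigma-1).$$
By (7), $f_\ell(a)=0$ if and only if $a\in\mathcal N+(\sigma-1)\mathbb F_2^I$. This condition does not involve $v$. So the image of $f_\ell$ has the same order as the group of $\sigma$-coinvariants of $\mathbb F_2^I/\mathcal N$. By (7) again, this is the order of the target of $f_\ell$.

Hence $f_\ell$ is onto, and Theorem B(1) follows. ∎
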